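\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\mathrm{CAT}(0)}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Algebraic $V(6)$ groups and groups acting on rational polygonal complexes are bi-automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
U.~Weiss, completing an argument of S.~Gersten and H.~Short, proved that algebraic $C(4)\&T(4)$ groups are bi-automatic. We go further in two directions. First, we prove bi-automaticity under the non-homogeneous condition $V(6)$, which lets the $C(4)\&T(4)$ and $C(6)$ patterns mix in one presentation. This was known when all pieces have length one. The proof rests on a criterion for graphs which also covers Helly groups and systolic groups. Second, we pass from squares to arbitrary polygons with rational angles: a group acting geometrically on a $\CAT$ complex of such polygons is bi-automatic. This proves the conjecture of R.~Levitt and J.~McCammond on triangle-square complexes.
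\end{abstract}

\section{Introduction}

Let $\langle X\mid\RR\rangle$ be a finite presentation in which the relators are cyclically reduced and $\RR$ is closed under inversion and cyclic conjugation. A \emph{piece} is a non-empty common prefix of two different elements of $\RR$. Call $R_1\in\RR$ \emph{triangular} if there are $R_2,R_3\in\RR$ such that cancellation occurs in each of the products $R_1R_2$, $R_2R_3$ and $R_3R_1$. The presentation satisfies the algebraic \emph{$V(6)$ condition} if:
\begin{enumerate}[(a)]
\item No element of $\RR$ is a product of fewer than four pieces.
\item No triangular element of $\RR$ is a product of fewer than six pieces.
\end{enumerate}
Part (a) is $C(4)$, and $T(4)$ says that there are no triangular elements. So each of $C(4)\&T(4)$ and $C(6)$ implies $V(6)$. The condition is non-homogeneous in the spirit of Juh\'asz \cite{Juh89}: which of the two patterns applies may change from one relator to another, and even within a relator.

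Gersten and Short \cite{GS90,GS91} treated the classical small-cancellation conditions, and Weiss \cite{Wei10} closed a gap in their proof for $C(4)\&T(4)$. The two classical cases have since been absorbed into separate theories. Groups with a $C(4)\&T(4)$ presentation are quadric \cite{Hod20}, and quadric groups are Helly and hence bi-automatic \cite{CCGHO}. Groups with a $C(6)$ presentation are systolic \cite{Wis03} and hence bi-automatic \cite{JS06}; see \cite{CCG23,Oya26} for extensions of the systolic theorem. For the mixed condition, the best result we know of is due to Weiss \cite{Wei07} and requires all pieces to have length one. (Gilman \cite{Gil14} generalizes $C(3)\&T(6)$ under the same restriction.) We remove this requirement.

\begin{theorem}\label{thm:V6}
Every group with a finite $V(6)$ presentation is bi-automatic.
\end{theorem}

As in \cite{Wei10}, the algebraic theorem is deduced from a geometric one. For vertices $x,v$ of a graph, let $N_v(x)$ be the set of neighbors of $x$ which are closer to $v$ than $x$ is.

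\begin{theorem}\label{thm:graph}
Let $G$ act geometrically on a connected graph $\Gamma$. Assume that the following hold for all vertices $v,x,y$:
\begin{enumerate}
\item[\textup{(T)}] If $x,y$ are adjacent and $d(x,v)=d(y,v)$, then $N_v(x)\cap N_v(y)\neq\emptyset$.
\item[\textup{(Q)}] If $d(x,v)\geq2$, then some vertex belongs to $N_v(z)$ for every $z\in N_v(x)$.
\end{enumerate}
Then $G$ is bi-automatic.
\end{theorem}

Condition (T) is the usual triangle condition. Condition (Q) strengthens the quadrangle condition; for bipartite graphs it is the interval condition of \cite{BDS87}. Both hold in Helly graphs, directly by the Helly property, and in the $1$-skeleta of systolic complexes \cite{JS06} and of quadric complexes \cite{Ban88,Hod20}. So Theorem~\ref{thm:graph} contains the bi-automaticity theorems for these three classes. The paths in its proof are relatives of the directed geodesics of \cite{JS06} and the normal clique-paths of \cite{CCGHO}.

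The geometric theorem of \cite{Wei10} concerns diagrams made of squares. Our second main result allows polygons of many shapes at once.

\begin{theorem}\label{thm:rational}
Let $Y$ be a $2$-dimensional $\CAT$ complex made of convex Euclidean polygons, all of whose angles are rational multiples of $\pi$. Every group acting geometrically on $Y$ by cellular isometries is bi-automatic.
\end{theorem}

Nothing is assumed about the side lengths, and the group may have torsion.

\begin{corollary}\label{cor:LM}
The fundamental group of a compact non-positively curved complex of regular Euclidean polygons is bi-automatic.
\end{corollary}

For triangles alone, and for squares alone, this is due to Gersten and Short \cite{GS90}. For complexes containing both it is the conjecture of Levitt and McCammond \cite[Conjecture 1.2]{LM12}. Kandybo \cite{Kan24} showed that the geodesics they proposed need not fellow-travel. We use different paths, which run through the interiors of the polygons along finitely many directions and obey a turning rule modeled on the $B_2$ case of \cite{GS90}. Finite families of directions in complexes with rational angles also appear in \cite{OP21}. To make the paths recognizable by an automaton, we deform the directions by passing from a real solution of a linear system to an integer one, as in the theory of normal curves.

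Sections~\ref{sec:prelim} and~\ref{sec:diagrams} contain background and a lemma on $V(6)$ diagrams. Theorem~\ref{thm:graph} is proved in Section~\ref{sec:graph}, Theorem~\ref{thm:V6} in Section~\ref{sec:V6}, and Theorem~\ref{thm:rational} in Section~\ref{sec:rational}. Section~\ref{sec:open} says what is left open.

\section{Preliminaries}\label{sec:prelim}

An action is \emph{geometric} if it is proper and cocompact. For vertices $a,b$ of a graph, $I(a,b)$ is the set of vertices on geodesics from $a$ to $b$. A finite path is regarded as staying at its terminal point after it ends. Two paths $\gamma,\gamma'$ are \emph{$k$-fellow-travelers} if $d(\gamma(i),\gamma'(i))\leq k$ for all $i$. For bi-automatic groups see \cite{EPS92}. We use them only through the following criterion.

\begin{definition}[Regular path system]
Let $G$ act on a graph $\Gamma$. A set $\LL$ of finite edge paths is \emph{regular} if there are a directed graph $M$ with a $G$-action, $G$-invariant sets of \emph{initial} and \emph{final} vertices of $M$, and an equivariant finite-to-one map $M\to\Gamma$ taking edges to edges, such that $\LL$ is the set of images of the directed paths from initial vertices to final ones. The vertices of $M$ are called \emph{states}.
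\end{definition}

\begin{proposition}[\'Swi\k{a}tkowski {\cite[Theorem 1.1]{Swi06}}]\label{prop:swiat}
Let $G$ act geometrically on a connected graph, let $\LL$ be a regular path system, and let $v_0$ be a vertex. Assume that any two vertices of $Gv_0$ are joined by a member of $\LL$. Assume also that there is a constant $k$ with the following property: two members with endpoints in $Gv_0$, which have the same initial vertex or the same terminal vertex and whose other endpoints are at distance $\ell$, are $k(\ell+1)$-fellow-travelers. Then $G$ is bi-automatic.
\end{proposition}

In \cite{Swi06} all members have their endpoints in $Gv_0$. This is arranged by shrinking the sets of initial and final states.

\section{van Kampen diagrams}\label{sec:diagrams}

We follow the terminology of \cite[Chapter V]{LS77}; for diagrams over general $2$-complexes see \cite{MW02}. A \emph{disc diagram} will mean a diagram homeomorphic to a closed disc. Suppose each of its corners is given an angle. The \emph{turning} at a boundary vertex is $\pi$ minus the sum of the angles there. We need the following form of the combinatorial Gauss--Bonnet formula \cite{MW02}.

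\begin{lemma}\label{lem:GB}
If the exterior angles of each region of a disc diagram sum to at least $2\pi$, and the angles at each inner vertex sum to at least $2\pi$, then the total turning along the boundary is at least $2\pi$.
\end{lemma}

Now fix a $V(6)$ presentation. A corner of a region is \emph{triangular} if the relator read from it is triangular; the direction of reading does not matter. If $a,b,c$ are edges at one vertex and each of the pairs $\{a,b\}$, $\{b,c\}$, $\{c,a\}$ forms a corner, then all three corners are triangular. The $V(6)$ condition says that cutting the boundary of a region into pieces takes at least four pieces, and at least six if one of the cuts is at a triangular corner.

If the boundary cycle of a disc diagram is divided into paths, called \emph{sides}, then an \emph{outer arc} is a maximal sub-path of a side whose interior vertices have valence two.

\begin{lemma}\label{lem:polygon}
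There is no reduced disc diagram with at most three sides in which every outer arc is labeled by a piece, even if on one of the sides an outer arc may instead consist of two pieces meeting at a triangular corner.
\end{lemma}

\begin{proof}
Suppose there is one. Call the meeting point in a two-piece arc a \emph{notch}. Erase all vertices of valence two except the notches and the ends of the sides. Every edge is now labeled by a piece, so every region has at least four corners. Call a region, and its corners, \emph{large} if it has at least six corners. A region with a triangular corner is large. Give large corners the angle $2\pi/3$ and all others the angle $\pi/2$. The corners at an inner vertex of valence three are triangular, so the hypotheses of Lemma~\ref{lem:GB} hold.

Consider a boundary vertex which is not a notch and which has $n$ corners, $n'$ of them large. Its turning is $\pi-n\pi/2-n'\pi/6$. This is at most $-n'\pi/6$, except at the ends of the sides, where it is at most $\pi/2-n'\pi/6$. A notch has turning $\pi/3$, and its region has a large corner at each end of the arc. Charge $\pi/6$ to each of these two corners. Since all notches lie on one side, a corner can be charged twice only if there is a single side and the corner is at its endpoint. The total turning is therefore at most $3\pi/2+\pi/6<2\pi$, a contradiction.
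\end{proof}

\section{From geometric conditions to bi-automaticity}\label{sec:graph}

In this section we prove Theorem~\ref{thm:graph}. The graph $\Gamma$ is fixed and satisfies (T) and (Q).

\begin{definition}[Greedy path]
A geodesic $x_0,\ldots,x_n=v$ is \emph{greedy} if, for each $i\leq n-2$, the vertex $x_{i+2}$ is adjacent to every vertex of $N_v(x_i)$.
\end{definition}

Any two vertices are joined by a greedy path. Indeed, choose $x_1\in N_v(x_0)$, and let $x_{i+2}$ be the vertex provided by (Q) at $x_i$. Since $x_{i+1}\in N_v(x_i)$, we have $x_{i+2}\in N_v(x_{i+1})$. Terminal sub-paths of greedy paths are greedy.

The next lemma is the standard ladder argument for weakly modular graphs (compare \cite[Lemma 6.5]{CCGHO}).

\begin{lemma}\label{lem:ladder}
If $x\in I(a,w)$ and $b\in N_w(a)$, then $b\in I(a,y)$ for some $y\in\{x\}\cup N_w(x)$.
\end{lemma}

\begin{proof}
We use induction on $d(a,x)$. If $a=x$, take $y=b$. Otherwise choose $a_1\in N_x(a)\subseteq N_w(a)$. If $a_1=b$, take $y=x$. If not, (Q) gives $b_1\in N_w(a_1)\cap N_w(b)$. By induction $b_1\in I(a_1,y)$ for some $y\in\{x\}\cup N_w(x)$. Then $d(a,y)=2+d(b_1,y)$, so $b\in I(a,y)$.
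\end{proof}

\begin{proposition}\label{prop:greedy}
Let $(x_i)$ and $(x_i')$ be geodesics from $u$ to $v$ and to $v'$, where $v=v'$ or $v\in N_u(v')$. If both are greedy after their first vertex is removed, then they are $6$-fellow-travelers.
\end{proposition}

\begin{proof}
Write $a\leq b$ if $a\in I(u,b)$, and put $|a|=d(u,a)$ and $n=|v|$. This is a partial order, and $v\leq v'$. For $i\leq n$ let $h_i$ be the least value of $i-|m|$ over all $m$ with $m\leq x_i$ and $m\leq x_i'$. Then $d(x_i,x_i')\leq2h_i$, $h_0=0$, and $h_{i+1}\leq h_i+1$. We claim that
\[
h_i\geq2 \text{ and } i+2\leq n \quad\Longrightarrow\quad h_{i+2}\leq h_i .
\]
It follows that $h_i\leq3$ for all $i\leq n$, which proves the proposition.

Let $m$ realize $h_i\geq 2$; note that $i\geq2$. Choose $a\in N_{x_i}(m)$. Next we find a neighbor $a'$ of $m$ with $m<a'\leq x_i'$ and $a'\leq v$. This is clear if $v=v'$. Otherwise $x_i'\in I(v',m)$ and $v\in N_m(v')$, so Lemma~\ref{lem:ladder} gives $x''\in\{x_i'\}\cup N_m(x_i')$ with $v\in I(v',x'')$. Thus $m\leq x''\leq x_i'$ and $x''\leq v$. Since $|x''|\geq i-1>|m|$, we may take any $a'\in N_{x''}(m)$.

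Both $a$ and $a'$ belong to $N_v(m)$, so (Q) gives $b\in N_v(a)\cap N_v(a')$. By the choice of $m$ we have $a'\not\leq x_i$ and $a\not\leq x_i'$. Hence $b\not\leq x_i$ and $b\not\leq x_i'$. Lemma~\ref{lem:ladder}, applied to $x_i\in I(a,v)$, now gives $y\in N_v(x_i)$ with $b\leq y$. Applied to $x_i'\in I(a',v')$, it gives $y'\in N_{v'}(x_i')$ with $b\leq y'$. By greediness $y\leq x_{i+2}$ and $y'\leq x_{i+2}'$. So $b$ lies below both $x_{i+2}$ and $x_{i+2}'$. As $|b|=|m|+2$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:regular}
The greedy paths form a regular path system.
\end{lemma}

\begin{proof}
The final states are the pairs $(x,\emptyset)$. The other states are the triples $(x,S,x^+)$, where $S$ is a set of neighbors of $x$ and $x^+\in S$. Every state is initial and is mapped to its first entry. There is an arrow from $(x,S,x^+)$ to a state with first two entries $x^+,S'$ when:
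\begin{enumerate}[(i)]
\item $x$ is neither in $S'$ nor adjacent to a vertex of $S'$.
\item $S$ consists of $x^+$ and the neighbors of $x$ which are adjacent to a vertex of $S'$.
\item The third entry of the new state, if it has one, is adjacent to every vertex of $S$.
\end{enumerate}
Read a directed path backwards from a final state $(v,\emptyset)$, and suppose inductively that $S'=N_v(x^+)$. By (T), condition (i) holds exactly when $d(x,v)=d(x^+,v)+1$. Given this, (Q) shows that (ii) holds exactly when $S=N_v(x)$. Condition (iii) is then the definition of greediness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
By Proposition~\ref{prop:greedy}, greedy paths with the same endpoints are $6$-fellow-travelers. So are greedy paths from $u$ to $v'$ and to $v\in N_u(v')$. If $u'\in N_v(u)$, prefix $u$ to a greedy path from $u'$ to $v$; the proposition then shows that greedy paths from $u$ and from $u'$ to $v$ are $7$-fellow-travelers. By (T), any move of one endpoint along an edge is a composition of at most two moves of these kinds. Moving an endpoint a distance $\ell$ therefore gives $(14\ell+6)$-fellow-travelers. Apply Lemma~\ref{lem:regular} and Proposition~\ref{prop:swiat}.
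\end{proof}

\section{The algebraic condition implies bi-automaticity}\label{sec:V6}

In this section we prove Theorem~\ref{thm:V6}. Let $G=\langle X\mid\RR\rangle$ be a $V(6)$ presentation. The generators which occur in no relator generate a free factor which is a free group, and free products of bi-automatic groups are bi-automatic \cite{GS91b}. So we may assume that every generator occurs in a relator.

Let $K$ be the Cayley graph with one $2$-cell attached along each closed path labeled by a relator. Closed paths which differ by a cyclic shift or a reversal are counted once. The complex $K$ is simply connected and $G$ acts on it geometrically. A \emph{cell} will mean a closed $2$-cell of $K$.

\begin{lemma}\label{lem:embedded}
The boundary of every cell is a simple closed path.
\end{lemma}

\begin{proof}
Otherwise there is a relator $WW'$ with $W,W'$ non-empty and $W=1$ in $G$. Choose it, and a diagram $D$ for $W$, so as to minimize first the number of regions and then $|W|$. The boundary path of $D$ is simple, since a repeated vertex would give a shorter subword bounding a sub-diagram. So $D$ is a reduced disc diagram with one side.

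Let $U$ label an outer arc, with $W=W_1UW_2$. If the region along this arc had the label $UW_2W'W_1$, deleting it would leave a diagram with fewer regions for a word freely equal to $(W')^{-1}$. This contradicts minimality. So $U$ is a piece, contrary to Lemma~\ref{lem:polygon}.
\end{proof}

Consequently a non-trivial reduced path lying in two different cells is labeled by a piece.

Let $\Gamma$ be the graph whose vertices are the cells, two different cells being adjacent if they intersect. It is connected and $G$ acts on it geometrically. We verify (T) and (Q) for a fixed cell $v$. The \emph{level} of a cell is its distance from $v$ in $\Gamma$, and $B_k\subseteq K$ is the union of the cells of level at most $k$.

\begin{definition}[Convex ball]
The ball $B_k$ is \emph{convex} if the following holds for every cell $x$ of level $k+1$. Each non-trivial reduced path in $\partial x\cap B_k$ either lies in one cell of level $k$, or consists of two paths which do so and which meet at a triangular corner of $x$.
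\end{definition}

\begin{lemma}\label{lem:helly}
Let $C_1,C_2$ be cells and let $C_3$ be a cell or a convex ball. Then $C_1\cap C_3$ is empty or connected. If $C_1,C_2,C_3$ intersect pairwise, they have a common vertex.
\end{lemma}

\begin{proof}
Take vertices $p_{ij}\in C_i\cap C_j$ for $i<j$, and join them by edge paths $\alpha_i$ in $C_i$ to form a closed path. Choose the $\alpha_i$ and a diagram $D$ for this path so as to minimize first the number of regions and then the boundary length. No $\alpha_i$ has a non-trivial sub-path which is closed in $D$, since it could be cut off. No region with an edge on $\alpha_i$ maps to a cell of $C_i$, since $\alpha_i$ could be pushed across it.

Suppose that $D$ has a region, and let $D_0$ be a maximal disc sub-diagram. The boundary path of $D$ is that of $D_0$ with closed excursions inserted, and no excursion is a sub-path of a single $\alpha_i$. Hence $\partial D_0$ is divided into at most three sides, which are sub-paths of different $\alpha_i$. If $C_i$ is a cell, an outer arc on $\alpha_i$ lies in two different cells and so is a piece. If $C_3=B_k$, an outer arc on $\alpha_3$ lies on a cell of level $k+1$, and convexity applies. This contradicts Lemma~\ref{lem:polygon}.

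So $D$ is a tree, in which the $\alpha_i$ form a tripod. Its center gives a common vertex of the $C_i$, which is joined to $p_{ij}$ inside $C_i\cap C_j$. Taking $C_2=C_1$, with $p_{13}$ and $p_{23}$ arbitrary, gives the first statement.
\end{proof}

\begin{proposition}\label{prop:cells}
Every ball $B_k$ is convex, and $\Gamma$ satisfies \textup{(T)} and \textup{(Q)}.
\end{proposition}

\begin{proof}
The ball $B_0=v$ is convex. Assume that $k\geq1$ and that $B_{k-1}$ is convex. We prove (T) at level $k$, the convexity of $B_k$, and (Q) at level $k+1$.

\medskip\noindent\emph{Condition \textup{(T)}.} By Lemma~\ref{lem:helly}, two adjacent cells of level $k$ have a connected intersection which meets $B_{k-1}$. So some cell of level $k-1$ is adjacent to both.

\medskip\noindent\emph{Flanks.} Fix a cell $x$ of level $k+1$, and let $y\in N_v(x)$. The \emph{base} of $y$ is $y\cap B_{k-1}$. By Lemma~\ref{lem:helly} and convexity it is a vertex or an arc made of at most two pieces. The intersection $x\cap y$ is a vertex or a piece, and it is disjoint from the base. The two arcs of $\partial y$ which connect $x\cap y$ to the base are the \emph{flanks} of $y$. A flank is \emph{covered} if it lies in a cell other than $y$. We note two facts.
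\begin{enumerate}
\item[(F1)] If another cell $y'$ of level $k$ meets $x\cap y$, then $y'$ contains a flank of $y$. Indeed, $y\cap y'$ is connected and meets the base.
\item[(F2)] If both flanks of $y$ are covered, then neither end of $x\cap y$ is a triangular corner of $y$, and the base lies in one cell of level $k-1$. Indeed, $\partial y$ is then cut into at most five pieces, so none of the cuts is at a triangular corner.
\end{enumerate}

\noindent\emph{Convexity.} Write a non-trivial reduced path in $\partial x\cap B_k$ as $\alpha_1\cdots\alpha_m$, where $\alpha_i$ lies in a cell $y_i$ of level $k$ and $m$ is least. Let $s$ be the vertex between $\alpha_i$ and $\alpha_{i+1}$. There is an arc in $y_i\cap y_{i+1}$ from $s$ to $B_{k-1}$, and this arc must leave $\partial x$.

We claim that it does so at once. Otherwise it first runs along $\partial x$, say in the direction of $\alpha_{i+1}$. Both it and $\alpha_{i+1}$ follow the simple cycle $\partial y_{i+1}$, so $\alpha_{i+1}$ ends no later than the point where the arc leaves $\partial x$. Then $\alpha_{i+1}\subseteq y_i$, contrary to the minimality of $m$.

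So the first edge of the arc, together with the two edges of $\partial x$ at $s$, shows that the corners of $x$, $y_i$ and $y_{i+1}$ at $s$ are triangular. Moreover, $y_i$ and $y_{i+1}$ have a common flank starting at $s$. If $m\geq3$, both flanks of $y_2$ are covered, and this contradicts (F2). Hence $m\leq2$ and $B_k$ is convex.

\medskip\noindent\emph{Condition \textup{(Q)}.} By Lemma~\ref{lem:helly} and the convexity just proved, $A=x\cap B_k$ is a vertex or an arc. Every cell of $N_v(x)$ meets $A$. We need a cell of level $k-1$ meeting them all.

Suppose that $A$ lies in one cell $y_1\in N_v(x)$. By (F1), every other cell of $N_v(x)$ contains a flank of $y_1$, and so meets its base. If the base lies in one cell of level $k-1$, we are done. If not, (F2) shows that at most one flank is covered, so all the cells of $N_v(x)$ share a vertex of $B_{k-1}$.

Otherwise $A=\alpha_1\alpha_2$ as above. By (F2), the common flank of $y_1$ and $y_2$ is the only covered flank of either. By (F1), every cell of $N_v(x)$ contains it. Again all these cells share a vertex of $B_{k-1}$, and any cell of level $k-1$ containing that vertex is as required.
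\end{proof}

Theorem~\ref{thm:V6} now follows from Proposition~\ref{prop:cells} and Theorem~\ref{thm:graph}.

\section{Polygonal complexes with rational angles}\label{sec:rational}

In this section we prove Theorem~\ref{thm:rational}. Corollary~\ref{cor:LM} follows by passing to the universal cover. The complex $Y$ and the group $G$ are fixed throughout.

Attach a rectangle $e\times[0,1]$ to each $1$-cell $e$ along $e\times\{0\}$. The hypotheses are preserved, and now every $1$-cell lies in a polygon. There are finitely many orbits of polygons, so we can fix a multiple $N$ of $4$ such that all their angles are multiples of $2\pi/N$. \emph{From now on angles are measured in units of $\pi/N$.} A straight angle is $N$, and the angles of the polygons are even. Since $Y$ is $\CAT$, the polygons are embedded and no link contains a cycle shorter than $2N$ \cite[Chapter II.5]{BH99}.

Subdivide $Y$ barycentrically. The words \emph{polygon} and \emph{side} refer to the original cells. The words \emph{triangle}, \emph{edge} and \emph{vertex} refer to the subdivision.

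\subsection{Rulings}

A \emph{ruling} of a polygon $P$ is a family of parallel lines making integer angles with the sides of $P$. There are $N$ rulings. The parity of the angle does not depend on the side, so each ruling is \emph{even} or \emph{odd}. Modulo $G$, the straight lines which follow the rulings from the vertices may cross an edge in infinitely many points. We deform the rulings to prevent this.

\begin{lemma}\label{lem:rational}
For each ruling $\rho$ of each polygon $P$ there is a function $g_\rho\colon P\to\mathbb{R}$, affine on triangles and integer-valued on vertices, such that the following hold. Here $w(e,\rho)$ is the absolute value of the increment of $g_\rho$ along an edge $e\subseteq P$.
\begin{enumerate}[\upshape(a)]
\item The numbers $w(e,\rho)$ are $G$-invariant.
\item If $e$ lies on a side, then $w(e,\rho)$ depends only on $e$ and on the angle in $[0,N/2]$ between $e$ and $\rho$. In particular, it does not depend on $P$.
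\item For each triangle of $P$ there is a homeomorphism of its circle of directions which commutes with reversal, fixes the directions of its edges, and takes the level lines of each $g_\rho$ to the direction of $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_\rho$ be an affine function on $P$, with gradient of norm one, which is constant on the lines of $\rho$. Regard the $w(e,\rho)$ as unknowns. Impose (a) and (b), and impose $w(e,\rho)=0$ when $e$ is parallel to $\rho$. For each triangle and each $\rho$, impose also the equation $\sum\pm w(e,\rho)=0$ over its three edges, where the signs are those of the increments of $h_\rho$ around the triangle.

By (a), this is a homogeneous linear system with integer coefficients in finitely many unknowns. The absolute increments of the $h_\rho$ solve it, so there are rational solutions arbitrarily close to this one. For such a solution, the numbers $\pm w(e,\rho)$ are the increments of a function $g_\rho$ on $P$ which is affine on triangles. We let it vanish at some vertex.

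If the solution is close enough, then in each triangle the directions of the edges and of the level lines have the same cyclic order, and the same coincidences, as the directions of the edges and of the rulings. This gives (c). Finally, multiply by a common denominator.
\end{proof}

A \emph{leaf} is a level line of some $g_\rho$. A direction tangent to a leaf is called \emph{singular}, and it has the parity of $\rho$. \emph{From now on the angle between two directions in a triangle is measured after applying the homeomorphism in \textup{(c)}.} Edge directions are fixed, so the link of every point is isometric to its old link, with the singular directions in place of the directions of the rulings. This has the following consequences.
\begin{enumerate}
\item[(A1)] The link of each point is a graph with edges of length $1$ whose vertices are the singular directions. Adjacent directions have opposite parity, and there is no cycle shorter than $2N$. If the point is not a vertex, its link has diameter at most $N$.
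\item[(A2)] The exterior angles of a convex polygon inside a triangle sum to $2N$.
\item[(A3)] If two triangles share an edge $e$, their rulings correspond by straight continuation across $e$. That is, a leaf making the angle $j$ with a given direction of $e$ continues as a leaf making the angle $N-j$ with it. Corresponding rulings have the same parity and the same value of $w(e,\cdot)$.
\end{enumerate}

Define the \emph{length} of a segment in a triangle to be the sum, over all $\rho$, of the variation of $g_\rho$ along it. This is a norm on each triangle, and by (A3) these norms agree on common edges. Let $d$ be the resulting path metric on $Y$. It is $G$-invariant and bi-Lipschitz to the original one. Lengths and geodesics refer to $d$ from now on, and $L$ denotes the greatest length of an edge.

\subsection{Normal paths}

A \emph{singular path} is a concatenation of finitely many segments of leaves. Its \emph{angle} at an interior point is the distance in the link between its backward and forward directions. Put $\eps=1$ on even segments and $\eps=0$ on odd ones.

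\begin{definition}[Normal path]
A singular path is \emph{normal} if all its angles are at least $N$, except that the angle $N-1$ is allowed where it passes from an even segment to an odd one.
\end{definition}

By (A1), an angle is odd exactly when the parity changes. So a singular path is normal if and only if, at each interior point,
\begin{equation}\label{eq:normal}
N-\text{angle}\;\leq\;\eps_{\rm before}-\eps_{\rm after}.
\end{equation}
In a flat plane, a normal path follows two sides of a parallelogram, the even side first. We need three facts about these paths. They are proved in Sub-Sections~\ref{ssec:unique}, \ref{ssec:exist} and~\ref{ssec:thin}.

\begin{proposition}\label{prop:unique}
Normal paths are simple, and two normal paths with the same initial point and the same terminal point coincide.
\end{proposition}

\begin{proposition}\label{prop:exist}
From any vertex to any vertex there is a normal path, and it is a geodesic.
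\end{proposition}

\begin{proposition}\label{prop:thin}
There is a constant $C$ with the following property. If two normal paths between vertices have the same initial vertex and adjacent terminal vertices, or vice versa, then each lies in the $C$-neighborhood of the other.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Consider the union of the leaves on which the functions $g_\rho$ take integer values. It is $G$-invariant, it contains all vertices, and it meets each triangle in finitely many segments. We claim that it contains every normal path between vertices.

Cut such a path at the vertices it visits. On each portion all angles are at most $N$, by (A1), so there is no passage from odd to even. The portion is thus an even part followed by an odd part, either of which may be absent. Each part has all its angles equal to $N$ and has a vertex as an endpoint. At that vertex it lies at an integer level, and by (A3) it stays at an integer level each time it crosses an edge. This proves the claim.

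Let $\Lambda$ be the component of the union which contains the vertices. Make it a graph by marking the points where its segments meet each other or cross edges. These points have rational barycentric coordinates, so the arcs between them have rational lengths. There are finitely many orbits of arcs, so we can subdivide them all into arcs of one common length. Then $G$ acts geometrically on the graph $\Lambda$, and its graph metric is quasi-isometric to $d$.

Normal paths between vertices are edge paths of $\Lambda$, and normality is a condition on pairs of consecutive arcs. Hence they form a regular path system. As states one takes the vertices of $Y$, which are the initial states, and the oriented arcs of $\Lambda$, each mapped to its terminal point. The states lying over vertices of $Y$ are final.

Let $\gamma,\gamma'$ be as in Proposition~\ref{prop:thin}, parametrized by length. They are geodesics which start within $L$ of each other. So $d(\gamma(s),\gamma'(s'))\leq C$ implies $|s-s'|\leq C+L$, and $\gamma,\gamma'$ are $(2C+L)$-fellow-travelers for $d$. Moving an endpoint one edge at a time gives the linear bound required in Proposition~\ref{prop:swiat}. Hence $G$ is bi-automatic.
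\end{proof}

\subsection{Normal paths are unique}\label{ssec:unique}

Let $c$ be a simple closed piecewise linear curve in $Y$. Cut finitely many triangles into convex polygons so that $c$ lies in the $1$-skeleton, and fill $c$ with a reduced diagram $D$. It is a disc diagram because $c$ is simple, and it inherits angles, leaves and lengths from $Y$.

The directions at an inner point of $D$ map to a reduced closed path in a link, so the total angle there is at least $2N$. It is exactly $2N$ unless the point is a vertex of $D$. At a boundary point, the angle in $D$ is at least the angle of $c$. By (A2) and Lemma~\ref{lem:GB}, applied after a further subdivision:
\begin{quote}
\emph{Every simple closed piecewise linear curve in $D$, including $\partial D$, has total turning at least $2N$.}
\end{quote}
Here the turning at a point is $N$ minus the angle inside the curve. It is always less than $N$. We use three more estimates.
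\begin{enumerate}
	\item Where two singular segments meet, the turning is at most $N-1$.
	\item If these segments have the same parity, the turning is at most $N-2$.
	\item By \eqref{eq:normal}, the total turning at the interior points of a normal path in $\partial D$ is at most $\eps_{\rm first}-\eps_{\rm last}\leq 1$.
\end{enumerate}
In particular, if two normal paths leave a point of $\partial D$ along the boundary, with first segments having the values $\eps$ and $\eps'$, then the turning at that point is at most $N-\eps-\eps'$.

\begin{observation}\label{obs:straight}
A path in $Y$ whose angles are all at least $N$ is simple and meets each edge in a connected set. The same holds, for the edges of $D$, for a path through the interior of $D$ whose angles are at least $N$ on both sides.
\end{observation}

Indeed, otherwise there would be a simple closed curve with positive turning at no more than two points.

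\begin{proof}[Proof of Proposition~\ref{prop:unique}]
A simple closed normal sub-path would have total turning at most $1+(N-1)<2N$. So normal paths are simple. If two different normal paths have the same endpoints, then the point $p$ where they separate and the next point $q$ where they meet give two normal paths from $p$ to $q$ which form a simple closed curve. Let $\eps,\eps'$ be the values on their first segments. The total turning is at most
\[
(N-\eps-\eps')+\eps+\eps'+(N-1)<2N,
\]
a contradiction.
\end{proof}

\subsection{Normal paths exist}\label{ssec:exist}

Fix a vertex $u$ and put $f=d(u,\cdot)$. A path is \emph{ascending} if $f$ increases along it by its full length. Such a path is a geodesic, and any path with the same endpoints and the same length is ascending too. Sub-paths and concatenations of ascending paths are ascending. A direction at $x$ is \emph{descending} if a short segment arriving at $x$ from that direction is ascending.

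We need a local model. Let $\xi_0,\ldots,\xi_a$ be consecutive singular directions along an embedded arc in the link of a point $x$, where $1\leq a\leq N-1$. The short segments leaving $x$ in the directions of this arc sweep out a \emph{sector} $S$ of \emph{width} $a$. It is a finite union of wedges in triangles.

By (A3), the singular directions at all points of $S$ can be numbered consistently modulo $2N$ so that $\xi_i$ has the number $i$. After changing signs and adding constants, the functions $g_\rho$ on the wedges glue to continuous functions $g_0,\ldots,g_{N-1}$ on $S$ which vanish at $x$. The function $g_i$ is constant in the directions $i$ and $i+N$, and it increases in the directions strictly between $i$ and $i+N$. We note two consequences.
\begin{enumerate}
	\item The pair $(g_0,g_a)$ identifies $S$ with a neighborhood of the corner of a quadrant.
	\item If the directions of a path in $S$ stay between two consecutive singular directions, then all the $g_i$ are monotone along it. Its length is then $\sum_i|\Delta g_i|$, where $\Delta g_i$ is the increment of $g_i$, and no path in $S$ with the same endpoints is shorter.
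\end{enumerate}

\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item If an ascending path reaches $x$ from a sufficiently close point in the interior of a sector of width one at $x$, then both sides of the sector are descending.
\item Every point $x\neq u$ has a descending singular direction.
\item All angles of an ascending singular path are at least $N-1$.
\item If an ascending singular path passes from odd to even at $x$ with angle $N-1$, then its points just after $x$ have an odd descending direction.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z$ near $x$, let $r(z)$ be the length of the segment from $z$ to $x$. The function $r$ is $1$-Lipschitz on each triangle containing $x$, so $d(z,x)=r(z)$ when $r(z)$ is small.

(1) From a point $z$ inside the sector, there are two paths to $x$ along the coordinate lines of $(g_0,g_1)$. They arrive along the two sides of the sector. Both have length $\sum_i|g_i(z)|=d(z,x)$, so both are ascending.

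(2) For small $\delta>0$, every path from $u$ to $x$ meets the compact set $\{r=\delta\}$. So $f(x)=f(z)+\delta$ for some $z$ in this set, and the direction of $z$ is descending. If it is not singular, apply (1).

(3) The angle is not zero, since the path is a geodesic. Suppose it is $a\leq N-2$ at $x$. Take the sector from the backward direction $\xi_0$ to the forward direction $\xi_a$. On this sector $g_{N-1}$ vanishes only at $x$, so a nearby leaf of $g_{N-1}$ cuts off the corner. Along this leaf all the $g_i$ are monotone and $g_{N-1}$ is constant, whereas $g_{N-1}$ is not constant along the corner. The path can therefore be shortened, a contradiction.

(4) In the sector of width $N-1$, the path arrives in the direction $N$ and leaves in the direction $N-1$. So it follows two sides of a small coordinate rectangle, whose far corner on the path can be any point just after $x$. The other two sides have the same total length, and they arrive at that point in the odd direction $N$.
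\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Call a point \emph{odd} if it has an odd descending direction. Call an ascending singular path \emph{preferred} if it arrives along an odd segment at every odd point on it, other than its initial point. By parts (3) and (4) of Lemma~\ref{lem:local}, a preferred path is normal. Concatenations of preferred paths are preferred, and only finitely many vertices lie in a bounded set. So it is enough to show that each vertex $v\neq u$ is the end of a non-trivial preferred path which starts at a vertex. We trace this path backwards from $v$ in two phases, stopping as soon as another vertex is reached.

In the first phase, follow odd descending directions for as long as possible. By Lemma~\ref{lem:local}(3) and parity, the traced path has all its angles at least $N$. It stays in a bounded set, so by Observation~\ref{obs:straight} it passes through only finitely many triangles. Thus the phase ends, either at a new vertex or at a point which is not odd. In the latter case, which includes the possibility that $v$ is not odd, we go on to the second phase and follow even descending directions.

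Let $y\neq u$ be a point which is not odd. By Lemma~\ref{lem:local}(2) it has an even descending direction $\xi$. We claim that the points $z$ near $y$ in the direction $\xi$ are not odd either. Otherwise, a short step from $z$ in an odd descending direction leads into the interior of a sector of width one at $y$ which has $\xi$ as a side. By Lemma~\ref{lem:local}(1) the other side of this sector, which is odd, would be descending at $y$.

So if the second phase met an odd point before reaching a vertex, there would be a first such point $z$. As $z$ is not a vertex, (A1) and Lemma~\ref{lem:local}(3) show that its odd descending direction makes the angle $N-1$ with the traced path. By Lemma~\ref{lem:local}(4), the points traced just before $z$ would be odd as well, a contradiction.

The second phase can therefore be continued until it reaches a vertex. Its angles are at least $N$, so by Observation~\ref{obs:straight} this happens after finitely many triangles. Read forwards, the traced path is preferred.
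\end{proof}

\subsection{Normal paths fellow-travel}\label{ssec:thin}

Let $D$ be a diagram as in Sub-Section~\ref{ssec:unique}. A \emph{ray} in $D$ is a singular path through the interior, with angles at least $N$ on both sides, which is continued until it reaches $\partial D$. Every singular direction pointing into the interior starts a ray. The continuation is always possible because inner angles are at least $2N$, and it terminates by Observation~\ref{obs:straight}. Interior points of rays contribute no positive turning to any curve.

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Inequality \eqref{eq:normal} is preserved if we reverse the paths and exchange even and odd. The argument below is not affected by this exchange. So we may assume that $\gamma$ and $\gamma'$ start at the same vertex and end at the two ends of an edge $e$. By Propositions~\ref{prop:unique} and~\ref{prop:exist} they are geodesics. Stop each of them when it first meets $e$; this removes a length of at most $L$.

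If they now end at the same point, they coincide. Otherwise, by Proposition~\ref{prop:unique}, they agree up to a point $p\notin e$ and are disjoint afterwards. Discard the common part. Then $\gamma$, $\gamma'$ and a segment of $e$ form a simple closed curve. Let $D$ be a reduced diagram for it, and let $\eps,\eps'$ be the values on the first segments of $\gamma,\gamma'$.

Let $x$ be a point of $\gamma$ which is not a vertex of $D$. Put $t=1$ if $\gamma$ is even at $x$, and $t=0$ otherwise. The total turning along $\gamma$ is at most $\eps-t$ between $p$ and $x$, and at most $t$ between $x$ and any later point.

Let $\tau$ be a ray from $x$ making the angle $N/2$ with $\gamma$. It does not end on $\gamma$, since that would give a simple closed curve with total turning at most $N/2+1+(N-1)<2N$. So it ends on $\gamma'$ or on $e$. It is enough to bound the length of $\tau$.

The ray $\tau$ divides $D$ into two parts. For $z\in\tau$, let $\sigma_z$ be a ray from $z$ into the part not containing $p$, which makes the angle
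\[
\theta=N/2+t
\]
with the portion of $\tau$ leading back to $x$. Note that $1\leq\theta\leq N-1$. Only finitely many of these rays contain a vertex of $D$, as one sees by tracing back from the vertices, and we discard them. The others follow leaves, continued across edges as in (A3). We claim that they are pairwise disjoint and end on $e$. Each alternative gives a simple closed curve with total turning less than $2N$:
\begin{enumerate}
\item If $\sigma_z$ returns to $\tau$, the curve has positive turning at only two points.
\item If $\sigma_z$ meets $\sigma_{z'}$, the triangle they form with $\tau$ has total turning at most $\theta+(N-\theta)+(N-1)=2N-1$.
\item If $\sigma_z$ ends on $\gamma$, consider the triangle formed by $\tau$, $\sigma_z$ and $\gamma$. The contributions of $x$, of $z$, of the end of $\sigma_z$, and of $\gamma$ add up to at most
\[
N/2+(N-\theta)+(N-1)+t=2N-1 .
\]
\item If $\sigma_z$ ends on $\gamma'$, consider the curve which goes from $p$ along $\gamma$ to $x$, along $\tau$ to $z$, along $\sigma_z$, and back along $\gamma'$. Its inner angle at $z$ is $2N-\theta$. The contributions of $p$, of $\gamma$, of $x$, of $z$, of the end of $\sigma_z$, and of $\gamma'$ add up to at most
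\[
(N-\eps-\eps')+(\eps-t)+N/2+(\theta-N)+(N-1)+\eps'=2N-1 .
\]
\end{enumerate}

So the map taking $z$ to the end of $\sigma_z$ is an injective, piecewise affine map from $\tau$, minus finitely many points, into $e$. Give $\tau$ the measure $|dg_\rho|$, where $\rho$ is the ruling which $\sigma_z$ follows at $z$. By (A3) this transverse measure is preserved along the rays. Its image on $e$ is bounded by the length measure, since length is the sum of all the $|dg_\rho|$. Hence
\[
\int_\tau|dg_\rho|\leq L .
\]
On each segment of $\tau$, the ruling $\rho$ differs from the ruling of $\tau$. Modulo $G$ there are finitely many ways to choose a triangle and two different rulings of it. So there is a constant $C_0$, depending only on the functions $g_\rho$, such that the length of $\tau$ is at most $C_0\int_\tau|dg_\rho|\leq C_0L$.

Thus every point of $\gamma$ is within $C_0L$ of $\gamma'\cup e$, and the same holds with the two paths exchanged. Allowing for the parts removed at the start, we may take $C=(C_0+2)L$.
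\end{proof}

\section{Concluding remarks}\label{sec:open}

Two stronger statements are not proved here.

The first is Theorem~\ref{thm:rational} without the assumption on the angles. This is the question whether all groups acting geometrically on $2$-dimensional $\CAT$ complexes are bi-automatic \cite[Question 43]{FHT11}. The answer is negative in dimension three \cite{LeM21}, and a conjectured counterexample in dimension two is mentioned in \cite{LM12}. Rational angles give us a finite family of directions which is closed under straight continuation, and we have no substitute for it. Theorem~\ref{thm:rational} shows that a counterexample cannot act geometrically on any $\CAT$ polygonal complex with rational angles.

The second is Theorem~\ref{thm:V6} for the most general non-homogeneous conditions, $W$ and $W^*$ of Huck and Rosebrock \cite{HR95}. When the pieces are long, these conditions give a non-positively curved metric on each reduced diagram, but not on the Cayley complex itself, so Section~\ref{sec:rational} does not apply to them.

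\end{document}
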